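\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title[Thin parts of random hyperbolic manifolds]{Benjamini--Schramm convergence, short descriptions and random hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperbolic $4$-manifold chosen uniformly among those of volume at most $V$ does not converge to hyperbolic space in the sense of Benjamini and Schramm. The same holds for non-compact arithmetic hyperbolic $3$-manifolds, and for hyperbolic $3$-manifolds with a small fixed lower bound on the systole. The proof shows that a manifold with a small thin part has a shorter description than a typical manifold of the same volume.
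\end{abstract}

\maketitle

\section{Introduction}

Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet~\cite{7s} carried the notion of Benjamini--Schramm convergence over from graphs to locally symmetric spaces. In this paper a \emph{hyperbolic manifold} is complete, connected and of finite volume. It is not assumed to be compact or orientable. For such a manifold $M$ and for $R>0$ put
\[
M_{<R}:=\{x\in M:\inj(x)<R\},\qquad M_{\ge R}:=M\setminus M_{<R},
\]
where $\inj$ is the injectivity radius. A sequence $M_i$ of hyperbolic $n$-manifolds \emph{Benjamini--Schramm converges to $\HH^n$} if for every $R>0$
\[
\vol\big((M_i)_{<R}\big)/\vol(M_i)\longrightarrow 0 .
\]

For a simple Lie group of higher rank, every sequence of locally symmetric spaces whose volumes tend to infinity converges in this sense to the symmetric space~\cite{7s}. For congruence arithmetic manifolds see \cite{7s,Fr,FHR}. General hyperbolic manifolds need not converge, as towers of cyclic covers show. One may still ask whether convergence is \emph{typical} when the manifolds are ordered by volume. This question is raised in the introduction of the survey of Fr\k{a}czyk, Hurtado and Raimbault~\cite{FHR}. It makes sense for $n\ge4$, where there are finitely many hyperbolic $n$-manifolds of volume at most $V$. In dimension three one has to restrict to a class with the same finiteness property.

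For surfaces the analogous question has a positive answer in the standard random models~\cite{BM,MP,Mo}. Petri and Raimbault~\cite{PR} studied a model of random $3$-manifolds with boundary whose limit is not $\HH^3$, but their model samples only a special family of manifolds. For the uniform measure and $n\ge4$, the basic result is that of Burger, Gelander, Lubotzky and Mozes~\cite{BGLM}: the number of hyperbolic $n$-manifolds of volume at most $V$ lies between $V^{aV}$ and $V^{bV}$, for some $b>a>0$ and all large $V$. Related counts appear in \cite{BGLS,GL}. Since the correct exponent is unknown, these bounds do not say what a typical manifold looks like.

We show that the answer is negative in dimensions three and four. Manifolds are counted up to isometry.

\begin{theor}\label{A}
Let $\mathcal C$ be one of the following classes:
\begin{enumerate}
\item all hyperbolic $4$-manifolds;
\item the orientable hyperbolic $3$-manifolds with systole at least $\delta$, where $\delta>0$ is fixed and sufficiently small;
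\item the orientable non-compact arithmetic hyperbolic $3$-manifolds.
\end{enumerate}
Let $\mathcal C(V)$ be the set of members of $\mathcal C$ of volume at most $V$. Then there are $R,\epsilon>0$ such that for all large $V$
\[
\frac{\#\{M\in\mathcal C(V):\vol(M_{<R})\le\epsilon V\}}{\#\,\mathcal C(V)}\le V^{-V/300}.
\]
\end{theor}

Thus, with overwhelming probability, a definite proportion of the points of a random manifold in $\mathcal C(V)$ lie on essential loops of bounded length.

The main step is an explicit upper bound, valid in every dimension, for the number of manifolds with a small thin part. Let $\omega_n$ be the volume of the unit sphere $S^{n-1}\subset\mathbb R^n$, let $\xi=(\xi_1,\dots,\xi_n)$ be a uniformly distributed point of this sphere, and put
\[
L_n:=\EE\Big[\Big(\frac{2}{1+|\xi_1|}\Big)^{n-1}\Big],\qquad
\kappa_n:=\frac{(n-1)2^{n-1}}{\omega_nL_n^2}.
\]
We shall see that $\kappa_3=1/(2\pi)$ and $\kappa_4=27/256$. Put
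\[
c_3:=\frac{5}{12\pi},\qquad c_n:=\kappa_n\quad(n\ge4).
\]

\begin{theor}\label{B}
Let $n\ge3$. If $n=3$, fix $\delta>0$ and consider only manifolds with systole at least $\delta$. For every $\eta>0$ there are $R,\epsilon>0$ such that, for all large $V$, the number of hyperbolic $n$-manifolds $M$ with
\[
\vol(M)\le V\quad\text{and}\quad\vol(M_{<R})\le\epsilon V
\]
is at most $V^{(c_n+\eta)V}$.
\end{theor}

The proof is a compression argument. As in \cite{BGLM}, a manifold is determined by a graph of bounded degree on a net in its thick part, together with $O(V)$ further bits. Once a spanning tree is known, each remaining edge costs about $\log_2V$ bits. However, an edge costs only $O(1)$ bits if its ends are already joined by a short path. So we look for a graph with few edges beyond a spanning tree which joins nearby points by short paths. When the thin part is small, we obtain one from a Poisson process of low intensity, by keeping only those pairs of points which cannot be joined by two or three shorter steps.

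Several of these ideas have earlier sources. Replacing a graph by a sparser one at bounded distance is the idea behind Elek's combinatorial cost~\cite{El}, and the fact that cost bounds the number of finite models appears in the work of Dykema, Kerr and Pichot~\cite{DKP}. The rule with two steps defines Toussaint's relative neighbourhood graph~\cite{To}. Poisson processes of vanishing intensity in hyperbolic spaces were studied in \cite{BCP,DCELU}, and were applied to cost in higher rank in \cite{FMW}. What we need here is a numerical value for the density of the resulting graph which is small enough to compare with actual families of manifolds.

The families are obtained by gluing the four-dimensional block of Kolpakov and Slavich~\cite{KoS}, and by gluing doubled regular ideal octahedra as in~\cite{CFMP}. They give $V^{(c-o(1))V}$ manifolds, with $c=9/(8\pi^2)$ in dimension four and $c=1/(2v_8)$ in dimension three. Here $v_8=3.6638\dots$ is the volume of the regular ideal octahedron. Theorem~\ref{A} then comes down to the inequalities
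\[
\frac{27}{256}<\frac{9}{8\pi^2}\qquad\text{and}\qquad\frac5{12\pi}<\frac1{2v_8}.
\]

The margins are narrow. Our bounds do not decide the question for $n\ge5$, for closed manifolds alone, or for orientable $4$-manifolds alone. We expect the same answer in those cases.

\begin{conj}
For every $n\ge4$, a uniformly random hyperbolic $n$-manifold of volume at most $V$ does not Benjamini--Schramm converge to $\HH^n$ as $V\to\infty$. The same is true within the closed manifolds and within the orientable manifolds.
\end{conj}

\section{Describing manifolds by graphs}

\begin{conv}\label{conv}
Until the end of Section~\ref{sec:count} we fix $n\ge3$. If $n=3$ we also fix $\delta>0$, and all manifolds have systole at least $\delta$. The letter $C$ denotes constants depending only on $n$ and $\delta$, and we assume $V\ge1$.

Fix $\mu\in(0,1)$ so small that $2\mu$ is less than the Margulis constant of $\HH^n$, and less than $\delta$ if $n=3$. Put $r:=\mu/20$.
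\end{conv}

We use the thick-thin decomposition in the following form (see \cite[Chapter D]{BP}). If $0<\nu\le\mu$, then $M_{\ge\nu}$ is compact and connected, and its inclusion in $M$ induces an isomorphism of fundamental groups. Indeed, the components of $M_{<\nu}$ are cusps and tubes around closed geodesics. The core of a tube has codimension at least three if $n\ge4$, and there are no tubes if $n=3$. We also recall that the function $\inj$ is $1$-Lipschitz.

\begin{defn}
For each manifold $M$ choose a maximal subset $\cN=\cN(M)$ of $M_{\ge\mu/2}$ whose points are at distance at least $r$ from one another. Let $G(M)$ be the graph with vertex set $\cN$ in which two points are adjacent if their distance is less than $2r$.
\end{defn}

The balls $B(x,r/2)$, $x\in\cN$, are embedded and disjoint. Hence $|\cN|\le C\vol(M)$. The preimage of $\cN$ in $\HH^n$ is $r$-separated, so the number of points of $\cN$ in a ball of $M$ is bounded in terms of the radius. In particular $G(M)$ has degrees at most $C$. The open balls $B(x,r)$ cover $M_{\ge\mu/2}$, so $G(M)$ is connected.

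The next lemma is a version of the argument of \cite{BGLM}.

\begin{lem}\label{lem:nerve}
For any graph $G$, there are at most $e^{CV}$ manifolds $M$ of volume at most $V$ with $G(M)\cong G$.
\end{lem}

\begin{proof}
Let $\cN_0$ be the set of $x\in\cN$ for which $B(x,r)$ meets $M_{\ge\mu}$. Let $U$ and $U_0$ be the unions of the balls $B(x,r)$ over $\cN$ and over $\cN_0$ respectively. Both sets are connected, and
\[
M_{\ge\mu}\subset U_0\subset M_{\ge\mu/2}\subset U\subset M .
\]
Therefore $\pi_1(U_0)\to\pi_1(M_{\ge\mu/2})$ is surjective and $\pi_1(M_{\ge\mu/2})\to\pi_1(U)$ is injective. So the image of $\pi_1(U_0)$ in $\pi_1(U)$ is isomorphic to $\pi_1(M)$.

All non-empty intersections of the balls are convex. By the nerve theorem, this image is determined by the $2$-skeleton of the nerve of the balls together with the subset $\cN_0$ of its vertices. The $1$-skeleton of the nerve is $G(M)$, which has at most $CV$ vertices and at most $CV$ triangles. So, given $G$, there are at most $e^{CV}$ possibilities for $\pi_1(M)$. By Mostow--Prasad rigidity, $\pi_1(M)$ determines $M$.
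\end{proof}

\begin{defn}
Let $G$ be a connected graph with $|G|$ vertices. A \emph{$D$-scaffold} for $G$ is a graph $H$ on the same vertex set, with degrees at most $D$, such that any two vertices adjacent in $G$ are at distance at most $D$ in $H$.
\end{defn}

A scaffold is connected, but it need not be a subgraph of $G$.

\begin{lem}\label{lem:scaffold}
Fix $A,c>0$ and $D\ge2$. The number of isomorphism types of connected graphs $G$ with $|G|\le AV$ which have a $D$-scaffold with at most $|G|+cV$ edges is at most $V^{cV}e^{O(V)}$ as $V\to\infty$.
\end{lem}

\begin{proof}
There are $e^{O(V)}$ isomorphism types of trees with at most $AV$ vertices. The scaffold $H$ is obtained from a spanning tree by adding at most $k:=\lfloor cV\rfloor+1$ edges. For large $V$ this can be done in at most
\[
\big(eA^2V^2/k\big)^k=V^{cV}e^{O(V)}
\]
ways. At most $AVD^{D+1}$ pairs of vertices are within distance $D$ in $H$, and the edges of $G$ form a subset of these pairs. So there are $e^{O(V)}$ choices for $G$, given $H$.
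\end{proof}

\section{Irreducible pairs in hyperbolic space}

\begin{defn}
Let $\Pi$ be a subset of a metric space and let $0<\gamma\le1$. A pair $\{x,y\}$ of distinct points is \emph{$\gamma$-reducible} in $\Pi$ if there is a chain $x=z_0,z_1,\dots,z_k=y$, with $k\in\{2,3\}$ and with intermediate points in $\Pi$, such that
\[
d(z_{i-1},z_i)\le d(x,y)-\gamma\qquad(1\le i\le k).
\]
Otherwise the pair is \emph{$\gamma$-irreducible}.
\end{defn}

Put $h:=n-1$. Let $\Pi$ be a Poisson process in $\HH^n$ whose intensity is $\lambda$ times the volume. Let $P_{\lambda,\gamma}(t)$ be the probability that two given points at distance $t$ form a $\gamma$-irreducible pair in $\Pi$. By the Mecke equation~\cite[Chapter 4]{LP}, the mean number of irreducible pairs of points of $\Pi$ per unit volume is
\[
I(\lambda,\gamma):=\frac{\lambda^2\omega_n}{2}\int_0^\infty P_{\lambda,\gamma}(t)\sinh^ht\,dt .
\]
The aim of this section is the following estimate.

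\begin{prop}\label{prop:I}
We have $\limsup_{\gamma\to0}\limsup_{\lambda\to0}I(\lambda,\gamma)\le c_n$.
\end{prop}

We first describe the limit as $\lambda\to0$. Give $\mathbb R\times S^h$ the measure
\[
m:=\frac{h}{L_n}\,e^{h\sigma}\,d\sigma\,d\xi ,
\]
where $d\xi$ is the uniform probability measure on $S^h$. Call $(\sigma,\xi)$ and $(\sigma',\xi')$ \emph{adjacent} if
\[
e^{\sigma+\sigma'}|\xi-\xi'|^2<4 .
\]
Let $e_1$ be the first basis vector, and put $x_0:=(0,e_1)$ and $y_0:=(0,-e_1)$. For $s>0$ let $\Pi_s$ be a Poisson process with intensity $sm$. Let $q(s)$ be the probability that $x_0$ and $y_0$ are not joined by a chain of two or three adjacencies with intermediate points in $\Pi_s$.

\begin{lem}\label{lem:limit}
We have
\[
\limsup_{\gamma\to0}\limsup_{\lambda\to0}I(\lambda,\gamma)\le\kappa_n\int_0^\infty s\,q(s)\,ds .
\]
\end{lem}

\begin{proof}
Write $t=2\tau$ and substitute
\[
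s:=\frac{\lambda\omega_nL_n}{h2^h}\,e^{h\tau}.
\]
Since $\sinh^h(2\tau)\le2^{-h}e^{2h\tau}$, we have
\[
\frac{\lambda^2\omega_n}{2}\sinh^ht\,dt\le\lambda^2\omega_n2^{-h}e^{2h\tau}\,d\tau=\kappa_n\,s\,ds .
\]

Let $x,y$ be at distance $2\tau$, with midpoint $o$. A point of $\Pi$ in $B(o,\tau-\gamma)$ makes the pair reducible. So for $\tau\ge2$ we have $P_{\lambda,\gamma}(2\tau)\le e^{-\alpha s}$, where $\alpha>0$ depends only on $n$. If $\tau<2$ and $\lambda$ is small, then $s\le1$. Thus the integrands are dominated by $se^{-\alpha(s-1)}$. By Fatou's lemma it is enough to prove that, for each fixed $s$,
\begin{equation}\label{eq:pointwise}
\limsup_{\gamma\to0}\limsup_{\lambda\to0}P_{\lambda,\gamma}(2\tau)\le q(s).
\end{equation}

Fix $s$, so that $\tau\to\infty$ as $\lambda\to0$. Give the coordinates $(\sigma,\xi)$ to the point at distance $\tau+\sigma$ from $o$ in the direction $\xi$. We may assume that $x$ and $y$ have coordinates $x_0$ and $y_0$. The intensity of $\Pi$ is
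\[
\lambda\omega_n\sinh^h(\tau+\sigma)\,d\sigma\,d\xi ,
\]
and on each set $\{|\sigma|\le K\}$ it converges to $sm$ in total variation. Hence $\Pi$ and $\Pi_s$ can be coupled so as to agree on that set with probability tending to $1$. For points $z=(\sigma,\xi)$ and $z'=(\sigma',\xi')$ the hyperbolic law of cosines reads
\[
\cosh d(z,z')=\cosh(\sigma-\sigma')+\tfrac12\sinh(\tau+\sigma)\sinh(\tau+\sigma')\,|\xi-\xi'|^2 .
\]
Therefore, uniformly for $|\sigma|,|\sigma'|\le K$,
\[
\frac{\cosh d(z,z')}{\cosh(2\tau-\gamma)}\longrightarrow\tfrac14\,e^{\sigma+\sigma'+\gamma}\,|\xi-\xi'|^2 .
\]

Let $\beta>0$. A chain involves finitely many points and strict inequalities. So there are $K$ and $\gamma_0>0$ such that, with probability at least $1-q(s)-\beta$, there is a chain from $x_0$ to $y_0$ in $\Pi_s$ which lies in $\{|\sigma|\le K\}$ and whose two or three steps all satisfy $e^{\sigma+\sigma'}|\xi-\xi'|^2<4e^{-2\gamma_0}$. For $\gamma\le\gamma_0$ and small $\lambda$, such a chain shows that $\{x,y\}$ is $\gamma$-reducible whenever the coupling succeeds. This proves \eqref{eq:pointwise}.
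\end{proof}

\begin{lem}\label{lem:two}
The set $\Lambda$ of points adjacent to both $x_0$ and $y_0$ has $m(\Lambda)=1$. Consequently $\int_0^\infty s\,q(s)\,ds\le1$. Moreover,
\[
L_3=2,\qquad\kappa_3=\frac1{2\pi},\qquad L_4=\frac{32}{3\pi},\qquad\kappa_4=\frac{27}{256}.
\]
\end{lem}

\begin{proof}
Since $|\xi\mp e_1|^2=2(1\mp\xi_1)$, the set $\Lambda$ is given by $e^\sigma<2/(1+|\xi_1|)$. Integrating in $\sigma$ gives $m(\Lambda)=1$. Hence $q(s)\le e^{-s}$.

For $n=3$ the variable $|\xi_1|$ is uniform on $[0,1]$, so
\[
L_3=4\int_0^1\frac{du}{(1+u)^2}=2 .
\]
For $n=4$ it has density $\frac4\pi\sqrt{1-u^2}$. Putting $u=\cos2\theta$ we get
\[
L_4=\frac{32}{\pi}\int_0^1\frac{\sqrt{1-u^2}}{(1+u)^3}\,du=\frac{32}{\pi}\int_0^{\pi/4}\tan^2\theta\,\sec^2\theta\,d\theta=\frac{32}{3\pi}.
\]
The values of $\kappa_3$ and $\kappa_4$ follow from $\omega_3=4\pi$ and $\omega_4=2\pi^2$.
\end{proof}

This proves Proposition~\ref{prop:I} for $n\ge4$. In dimension three $\kappa_3$ exceeds $1/(2v_8)$, and we must use the chains with three steps. The next lemma completes the proof of the proposition.

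\begin{lem}\label{lem:three}
If $n=3$, then $\int_0^\infty s\,q(s)\,ds<5/6$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1: coordinates.}
Send $z=(z_1,z_2)\in\mathbb C^2\setminus\{0\}$ to the point $(\sigma,\xi)$, where $\sigma=\log|z|^2$ and $\xi\in S^2$ is the image of $z/|z|$ under the Hopf map. This sends $\pi^{-2}$ times Lebesgue measure to $e^{2\sigma}d\sigma\,d\xi=m$. It also sends $|z_1w_2-z_2w_1|^2$ to $e^{\sigma+\sigma'}|\xi-\xi'|^2/4$. So we may work in $\mathbb C^2$, with $x_0=(1,0)$ and $y_0=(0,1)$, and with $z$ adjacent to $w$ when $|z_1w_2-z_2w_1|<1$. Then
\[
\Lambda=\{|z_1|<1,\ |z_2|<1\}.
\]
Up to null sets, the other neighbours of $x_0$ and of $y_0$ form the sets
\[
A:=\{|z_2|<1<|z_1|\},\qquad B:=\{|z_1|<1<|z_2|\}.
\]

Let $S$ be a random variable with density $se^{-s}$ on $(0,\infty)$. Given $S=s$, let $X$ be the number of adjacent pairs $(z,w)\in A\times B$ of points of $\Pi_s$. The sets $\Lambda,A,B$ are disjoint, so $q(s)=e^{-s}\,\PP(X=0\mid S=s)$. Thus we must show that
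\[
\PP(X>0)>1/6 .
\]

For $z\in A$ let $f(z)$ be the measure of the set of points of $B$ adjacent to $z$, and put
\[
a:=\int_Af\,dm,\qquad b:=\int_Af^2\,dm .
\]
By the Mecke equation and the symmetry between $A$ and $B$,
\begin{equation}\label{eq:moments}
\EE(X\mid S)=aS^2,\qquad\EE(X^2\mid S)=aS^2+2bS^3+a^2S^4 .
\end{equation}

Let $U,U',U''$ be independent and uniform in the unit disc. Write $y=|z_1|^2$ and $\rho=|z_2|$. In these variables the measure on $A$ is $dy\cdot2\rho\,d\rho$, where $y>1$ and $0<\rho<1$. Replacing the variable $w_2$ by $z_1w_2-z_2w_1$ shows that
\[
f(z)=f_\rho(y):=\frac1y\,\PP\big(|U+\rho U'|^2>y\big).
\]
In particular
\begin{equation}\label{eq:fphi}
\int_1^\infty f_\rho(y)\,dy=\EE\,\phi(\rho U'),\qquad\text{where }\phi(u):=\EE\log^+|U+u|^2 .
\end{equation}

\medskip\noindent{\bf Step 2: $a>0.113$.}
The Laplacian of $\log^+|u|^2$ is $4\pi$ times the uniform probability measure on the unit circle. Hence, for $0<|u|\le1$,
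\[
\Delta\phi(u)=\frac4\pi\arccos\frac{|u|}2 .
\]
By concavity of $\arccos$ on $[0,\frac12]$, this lies between $2-\frac23|u|$ and $2$. The function $\phi$ is radial and $C^1$, and $\phi(0)=0$. Integrating twice gives
\begin{equation}\label{eq:phi}
\frac{|u|^2}2-\frac{2|u|^3}{27}\le\phi(u)\le\frac{|u|^2}2\qquad(|u|\le1).
\end{equation}
Now $\EE|U|^k=2/(k+2)$, so by \eqref{eq:fphi}
\[
a=\EE\,\phi(U'U'')\ge\frac18-\frac2{27}\cdot\frac4{25}>0.113 .
\]

\medskip\noindent{\bf Step 3: $b<0.0283$.}
The density of $U+\rho U'$ is radial and non-increasing. So $\PP(|U+\rho U'|^2>y)$ is a convex non-increasing function of $y$, and the same is true of $f_\rho$. Put $F(y):=\int_y^\infty f_\rho$. The graph of $f_\rho$ lies above its tangent lines, so $2|f_\rho'|F\ge f_\rho^2$. Integration by parts now gives
\[
\int_1^\infty f_\rho^2=f_\rho(1)F(1)-\int_1^\infty|f_\rho'|F\le f_\rho(1)F(1)-\frac12\int_1^\infty f_\rho^2 .
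\]
Thus $\int_1^\infty f_\rho^2\le\frac23f_\rho(1)F(1)$.

By \eqref{eq:fphi} and \eqref{eq:phi} we have $F(1)\le\rho^2/4$. Translating the unit disc by $u$ moves an area of at most $2|u|$ out of it. Hence $f_\rho(1)\le\frac2\pi\EE|\rho U'|=4\rho/(3\pi)$. Therefore
\[
b\le\int_0^1\frac23\cdot\frac{4\rho}{3\pi}\cdot\frac{\rho^2}4\cdot2\rho\,d\rho=\frac4{45\pi}<0.0283 .
\]

\medskip\noindent{\bf Step 4: the second moment.}
We have $\EE(S^ke^{-\theta S})=(k+1)!\,(1+\theta)^{-k-2}$. By the Cauchy--Schwarz inequality and \eqref{eq:moments},
\[
\PP(X>0)\ge\frac{\big(\EE\,Xe^{-S/4}\big)^2}{\EE\,X^2e^{-S/2}}
=\frac{36\,(4/5)^8}{6(2/3)^4a^{-1}+48(2/3)^5ba^{-2}+120(2/3)^6}.
\]
The numerator exceeds $6.03$. By Steps 2 and 3 the denominator is less than $10.5+14.1+10.6=35.2$. The quotient therefore exceeds $1/6$.
\end{proof}

\section{Counting manifolds with a small thin part}\label{sec:count}

\begin{prop}\label{prop:scaffold}
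For every $\eta>0$ there are $R,\epsilon,D>0$ with the following property. If $\vol(M)\le V$ and $\vol(M_{<R})\le\epsilon V$, then $G(M)$ has a $D$-scaffold with at most $|G(M)|+(c_n+\eta)V$ edges.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:I} we can fix $\gamma$ and $\lambda$ with $I(\lambda,\gamma)\le c_n+\eta/2$. Let $\rho\ge1$ be a large number, to be chosen below, and put
\[
\ell:=2\rho+1,\qquad J:=3^{\lceil\ell/\gamma\rceil},\qquad R:=\rho+(J+4)\ell+1 .
\]
Let $\Pi$ be a Poisson process on $M$ whose intensity is $\lambda$ times the volume.

Let $\mathcal P$ be the set of pairs $\{p,p'\}\subset\Pi\cap M_{\ge4\ell}$ which have $d(p,p')\le\ell$ and are $\gamma$-irreducible in $\Pi$. If $p\in M_{\ge4\ell}$, the covering map $\HH^n\to M$ is injective on the open ball of radius $4\ell$ around a lift of $p$, and it does not increase distances. A chain which starts at this lift and has at most three steps, each of length at most $\ell$, stays in that ball. So two given points of $M_{\ge4\ell}$ at distance $t\le\ell$ form an irreducible pair with probability at most $P_{\lambda,\gamma}(t)$. By the Mecke equation,
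\begin{equation}\label{eq:pairs}
\EE|\mathcal P|\le I(\lambda,\gamma)V\le(c_n+\eta/2)V .
\end{equation}

Call a vertex $x\in\cN$ \emph{good} if $\inj(x)\ge R-1$ and $B(x,\rho)$ contains a point of $\Pi$. In that case choose such a point $p(x)$. Call the other vertices \emph{bad}. For each $p\in\Pi\cap M_{\ge\mu/2}$ choose a vertex $\bar p\in\cN$ with $d(p,\bar p)<r$. Let $H$ be the graph on $\cN$ with the following edges, loops and repetitions being discarded:
\begin{enumerate}
\item the edge $\{x,\overline{p(x)}\}$, for each good vertex $x$;
\item the edge $\{\bar p,\bar p'\}$, for each $\{p,p'\}\in\mathcal P$;
\item every edge of $G(M)$ which has a bad endpoint.
\end{enumerate}

We check that $H$ is a scaffold. Each of its edges joins points at distance at most $\ell+1$ in $M$, so its degrees are bounded in terms of $\ell$. Let $x,y$ be adjacent in $G(M)$. If one of them is bad, they are adjacent in $H$. Suppose that both are good, so that $d(p(x),p(y))\le\ell$. A reducible pair can be replaced by at most three pairs, each shorter by at least $\gamma$. Repeating this, we join $p(x)$ to $p(y)$ by a chain in $\Pi$ of at most $J$ irreducible pairs, each of length at most $\ell$. The chain stays within distance $\rho+J\ell$ of $x$, and hence in $M_{\ge4\ell}$. So all its pairs belong to $\mathcal P$, and $x,y$ are at distance at most $J+2$ in $H$. Thus $H$ is a $D$-scaffold, where $D$ does not depend on $M$ or $\Pi$.

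It remains to count edges. There are at most $|\cN|$ edges of the first kind. If $x\in\cN$ and $\inj(x)<R-1$, then $B(x,r/2)\subset M_{<R}$. So there are at most $C\epsilon V$ such vertices. Any other vertex is bad with probability $e^{-\lambda v(\rho)}$, where $v(\rho)$ is the volume of a ball of radius $\rho$ in $\HH^n$. The degrees of $G(M)$ are at most $C$, so the expected number of edges of the third kind is at most
\[
C\big(\epsilon+e^{-\lambda v(\rho)}\big)V .
\]
Choose $\rho$ and $\epsilon$ so that this is at most $\eta V/2$. By \eqref{eq:pairs}, for some realization of $\Pi$ the graph $H$ has at most $|\cN|+(c_n+\eta)V$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Apply Proposition~\ref{prop:scaffold} with $\eta/2$ in place of $\eta$. By Lemma~\ref{lem:scaffold}, the manifolds being counted give at most $V^{(c_n+\eta/2)V}e^{O(V)}$ isomorphism types of graphs $G(M)$. By Lemma~\ref{lem:nerve}, each type comes from at most $e^{CV}$ manifolds. The product is at most $V^{(c_n+\eta)V}$ for large $V$.
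\end{proof}

\section{Thin parts of random manifolds}

We use two ideal Coxeter polytopes. In each case let $W$ be the group generated by the reflections in the facets. Its defining relations are those of a Coxeter group, read off from the dihedral angles. Each element of finite order is conjugate into the stabilizer of an edge of the polytope.

The first polytope is the regular ideal octahedron $P_3\subset\HH^3$. It is right-angled and has volume $v_8$. Colour its faces in a checkerboard pattern. Write $o_1,\dots,o_4$ for the reflections in the faces of one colour and $t_1,\dots,t_4$ for the others, with $t_i$ opposite to $o_i$. The relations say that the generators are involutions and that $t_i$ commutes with $o_j$ for $j\ne i$. The edge stabilizers are the groups $\langle t_i,o_j\rangle\cong(\mathbb Z/2)^2$ with $j\ne i$. The group $W$ is commensurable with $\mathrm{PGL}_2(\mathbb Z[\sqrt{-1}])$, so it is arithmetic.

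The second polytope is the ideal rectified $5$-cell $P_4\subset\HH^4$, for which we refer to \cite{KoS}. It has volume $2\pi^2/9$. Its facets are five octahedra, with reflections $o_1,\dots,o_5$, and five tetrahedra, with reflections $t_1,\dots,t_5$. Any two octahedra meet at the angle $\pi/3$, and the $i$-th tetrahedron meets the $j$-th octahedron at a right angle for $j\ne i$. There are no other faces of codimension two. So the relations say that the generators are involutions, that $(o_io_j)^3=1$ for $i\ne j$, and that $t_i$ commutes with $o_j$ for $j\ne i$. The edge stabilizers are the groups $\langle t_i,o_j,o_k\rangle\cong\mathbb Z/2\times S_3$ with $i,j,k$ distinct.

In both cases the symmetry group of the polytope is transitive on its ideal vertices. The next lemma lets us pass from subgroups to isometry types.

\begin{lem}\label{lem:rigid}
Let $n\in\{3,4\}$ and let $W$ be the reflection group of $P_n$. For any hyperbolic manifold $M$, the number of torsion-free subgroups $\Gamma\le W$ of index $N$ with $\HH^n/\Gamma$ isometric to $M$ is at most $e^{O(N)}$, uniformly in $M$.
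\end{lem}

\begin{proof}
Choose small horoballs at the $v$ ideal vertices of $P_n$, invariant under its symmetry group. Their $W$-orbit $\cH$ then consists of disjoint horoballs. Let $W'$ be the group of all isometries preserving $\cH$. An element of $W'$ close to the identity fixes each of the $v$ original horoballs, and so it is trivial. Thus $W'$ is discrete. Since it contains the lattice $W$, the index $j:=[W':W]$ is finite.

Let $\Gamma\le W$ be torsion-free of index $N$. The manifold $\HH^n/\Gamma$ is tiled by $N$ copies of $P_n$. So the horoballs of $\cH$ project to cusp neighbourhoods whose boundaries have volumes $\alpha k_1,\dots,\alpha k_c$. Here $\alpha$ is the volume of a vertex figure of $P_n$, and the $k_i$ are positive integers with sum $vN$.

Write $M=\HH^n/\Gamma_0$ and number its cusps. If $\HH^n/\Gamma$ is isometric to $M$, then $g\Gamma g^{-1}=\Gamma_0$ for some isometry $g$ of $\HH^n$. A cusp neighbourhood is determined by the volume of its boundary. Hence the $\Gamma_0$-invariant family $g\cH$ is determined by $(k_1,\dots,k_c)$, and there are at most $2^{vN}$ possibilities for it.

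If $(\Gamma_1,g_1)$ and $(\Gamma_2,g_2)$ give the same family, then $g_1^{-1}g_2\in W'$. So $\Gamma_1$ and $\Gamma_2$ are conjugate in $W'$. A subgroup of index $jN$ has at most $jN$ conjugates. There are therefore at most $jN2^{vN}$ subgroups $\Gamma$ in all.
\end{proof}

\begin{prop}\label{prop:lower}
As $V\to\infty$, the following hold.
\begin{enumerate}
\item There are at least $V^{(9/(8\pi^2)-o(1))V}$ hyperbolic $4$-manifolds of volume at most $V$.
\item There are at least $V^{(1/(2v_8)-o(1))V}$ orientable hyperbolic $3$-manifolds of volume at most $V$ which cover the reflection orbifold of $P_3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\ge4$ be even, and put $[k]:=\{1,\dots,k\}$. Fix the involutions
\[
\tau_1:=(1\,2)(3\,4)\cdots(k-1\ k),\qquad\tau_2:=(2\,3)(4\,5)\cdots(k\ 1).
\]
They generate a transitive group on $[k]$.

(1) Let $F:=\mathbb Z/5\cup\{\infty\}$. Let $o_i$ act on $F$ by exchanging $i$ with $\infty$ and sending every other $x$ to $2i-x$. For $i\ne j$ the two matchings $o_i,o_j$ together form a hexagon. By affine symmetry it suffices to check this for $i\equiv0$ and $j\equiv1$, where the hexagon is $\infty,1,4,3,2,0$. Thus $(o_io_j)^3$ acts trivially, and $\langle o_i,o_j\rangle\cong S_3$ acts simply transitively on $F$.

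Choose arbitrary fixed-point-free involutions $\tau_3,\tau_4,\tau_5$ of $[k]$. On $[k]\times F$ let $o_i$ act on the second coordinate, and let $t_i$ act by $\tau_i$ on the first. All the relations of $W$ hold, the action is transitive, and each edge stabilizer acts freely. Hence the stabilizer $\Gamma$ of the point $(1,\infty)$ is torsion-free of index $6k$, and
\[
\vol(\HH^4/\Gamma)=6k\cdot\frac{2\pi^2}9=\frac{4\pi^2}{3}k .
\]

Different choices give different subgroups. Indeed, two actions with the same stabilizer are conjugate by a bijection fixing $(1,\infty)$. This bijection commutes with the transitive group generated by $t_1$, $t_2$ and the $o_i$, so it is the identity. We obtain
\[
\big((k-1)!!\big)^3=k^{3k/2}e^{O(k)}
\]
subgroups. By Lemma~\ref{lem:rigid} they give at least $k^{3k/2}e^{-O(k)}$ isometry types. Now take $k$ to be the largest even integer with $4\pi^2k/3\le V$.

(2) Let $F:=\{0,1\}$, and let every $o_i$ exchange its two points. Choose arbitrary involutions $\tau_3,\tau_4$ of $[k]$ which exchange the odd numbers with the even numbers. As before we get a transitive action of $W$ on $[k]\times F$ in which each edge stabilizer acts freely. Every generator changes the parity of the sum of the two coordinates. So the stabilizer $\Gamma$ of $(1,0)$ is torsion-free and preserves orientation, and $\vol(\HH^3/\Gamma)=2kv_8$.

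The $\big((k/2)!\big)^2=k^ke^{O(k)}$ choices give distinct subgroups, by the same argument as in (1). We apply Lemma~\ref{lem:rigid} and take $k$ to be the largest even integer with $2kv_8\le V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
In case (1) we have
\[
\frac9{8\pi^2}-c_4=\frac9{8\pi^2}-\frac{27}{256}>0.1139-0.1055>\frac1{300}.
\]
So the result follows from Proposition~\ref{prop:lower}(1) and Theorem~\ref{B}, applied with a sufficiently small $\eta$.

The manifolds of Proposition~\ref{prop:lower}(2) are orientable, non-compact and arithmetic. Their systoles are at least the least translation length $\delta_0>0$ of a loxodromic element of the lattice $W$. So they belong to the class (3), and to the class (2) whenever $\delta\le\delta_0$.

Theorem~\ref{B} applies to the class (2) by definition. It also applies to the class (3), since the systoles in that class are uniformly bounded below. To see this, recall that in a non-uniform arithmetic Kleinian group the square of every element has as its trace an integer of an imaginary quadratic field~\cite[Chapter 8]{MR}. A bounded subset of $\mathbb C$ contains only finitely many such integers, over all these fields together.

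Finally,
\[
\frac1{2v_8}-c_3=\frac1{2v_8}-\frac5{12\pi}>0.1364-0.1327>\frac1{300}.
\]
So cases (2) and (3) follow from Proposition~\ref{prop:lower}(2) and Theorem~\ref{B} in the same way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{7s} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. (2) \textbf{185} (2017), 711--790.

\bibitem{BGLS} M.~Belolipetsky, T.~Gelander, A.~Lubotzky and A.~Shalev, \emph{Counting arithmetic lattices and surfaces}, Ann. of Math. (2) \textbf{172} (2010), 2197--2221.

\bibitem{BP} R.~Benedetti and C.~Petronio, \emph{Lectures on Hyperbolic Geometry}, Springer, 1992.

\bibitem{BM} R.~Brooks and E.~Makover, \emph{Random construction of Riemann surfaces}, J. Differential Geom. \textbf{68} (2004), 121--157.

\bibitem{BCP} T.~Budzinski, N.~Curien and B.~Petri, \emph{On Cheeger constants of hyperbolic surfaces}, arXiv:2207.00469.

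\bibitem{BGLM} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes, \emph{Counting hyperbolic manifolds}, Geom. Funct. Anal. \textbf{12} (2002), 1161--1173.

\bibitem{CFMP} F.~Costantino, R.~Frigerio, B.~Martelli and C.~Petronio, \emph{Triangulations of $3$-manifolds, hyperbolic relative handlebodies, and Dehn filling}, Comment. Math. Helv. \textbf{82} (2007), 903--933.

\bibitem{DCELU} M.~D'Achille, N.~Curien, N.~Enriquez, R.~Lyons and M.~\"Unel, \emph{Ideal Poisson--Voronoi tessellations on hyperbolic spaces}, arXiv:2303.16831.

\bibitem{DKP} K.~Dykema, D.~Kerr and M.~Pichot, \emph{Sofic dimension for discrete measurable groupoids}, Trans. Amer. Math. Soc. \textbf{366} (2014), 707--748.

\bibitem{El} G.~Elek, \emph{The combinatorial cost}, Enseign. Math. (2) \textbf{53} (2007), 225--235.

\bibitem{Fr} M.~Fr\k{a}czyk, \emph{Strong limit multiplicity for arithmetic hyperbolic surfaces and $3$-manifolds}, Invent. Math. \textbf{224} (2021), 917--985.

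\bibitem{FHR} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv:2307.01194.

\bibitem{GL} T.~Gelander and A.~Levit, \emph{Counting commensurability classes of hyperbolic manifolds}, Geom. Funct. Anal. \textbf{24} (2014), 1431--1447.

\bibitem{KoS} A.~Kolpakov and L.~Slavich, \emph{Symmetries of hyperbolic $4$-manifolds}, Int. Math. Res. Not. IMRN (2016), no.~9, 2677--2716.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{MR} C.~Maclachlan and A.~W.~Reid, \emph{The Arithmetic of Hyperbolic $3$-Manifolds}, Springer, 2003.

\bibitem{MP} M.~Magee and D.~Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi \textbf{11} (2023), e15.

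\bibitem{Mo} L.~Monk, \emph{Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus}, Anal. PDE \textbf{15} (2022), 727--752.

\bibitem{PR} B.~Petri and J.~Raimbault, \emph{A model for random three-manifolds}, Comment. Math. Helv. \textbf{97} (2022), 729--768.

\bibitem{To} G.~T.~Toussaint, \emph{The relative neighbourhood graph of a finite planar set}, Pattern Recognition \textbf{12} (1980), 261--268.

\end{thebibliography}

\end{document}
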